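\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\transp}{\mathsf{T}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}

\title[Local Rigidity of Constant-Curvature Minimal Surfaces]
{Local Rigidity of Constant-Curvature Minimal Surfaces in Complex
Hyperquadrics and Compact Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the minimal surfaces of nonzero constant Gaussian curvature
in complex hyperquadrics, with no assumption on topology or completeness.
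Negative curvature does not occur. A surface of positive curvature is
locally a Veronese sphere or a sphere built from two Bor\r{u}vka spheres.
Fullness, irreducibility, and finite isotropy are not assumed, and branch
points are allowed. The exclusion of negative curvature and the
continuation of germs to complete surfaces hold in every irreducible
symmetric space of compact type, which extends theorems of Bryant and
Wallach for round spheres. If the space is Hermitian, constant curvature
forces constant K\"ahler angle; for complex projective space this was
conjectured by Ohnita. The proof computes a Toeplitz determinant of the
extended solution and combines it with an ergodic argument on a binary
tree of loops.
\end{abstract}

\maketitle

\section{Introduction}

Let \(f:M\to Q_{n-2}\) be a minimal immersion of a connected surface with
constant Gaussian curvature \(K\). The surface may be an arbitrarily small
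disc. The existing classifications for \(K\neq0\) take \(M=\mathbb S^2\),
where holomorphic differentials vanish and harmonic sequences terminate.
Neither fact is available on a disc. We show that the global hypothesis
is nevertheless unnecessary: \(K<0\) is impossible, and for \(K>0\) every
germ continues to a whole two-sphere, which belongs to one of two explicit
families. The nonexistence and the continuation do not depend on the
target being a quadric.

\noindent\textbf{Relation with earlier work.}
Peng, Wang, and Xu \cite{PWX} determined the homogeneous minimal
two-spheres in hyperquadrics. Chi, Xie, and Xu \cite{CXX} described the
constantly curved ones that are also minimal in the ambient projective
space. Our starting point is the theorem of Jie and Jiao
\cite[Theorem~1.1]{JJ1} that a linearly full, irreducible minimal
two-sphere of constant curvature and finite isotropy order is of Veronese
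type. The same authors have since treated quaternionic projective spaces
\cite{JJ2} and the strongly isotropic case \cite{JJ3}, arriving at a list
of all immersed minimal two-spheres of constant curvature in both targets
\cite[Theorem~9.1]{JJ3}. For an immersed sphere, therefore,
Theorem~\ref{thm:quadric} below is known, although our proof needs no
division into cases by reducibility or isotropy. Those papers do not treat
other surfaces, negative curvature, or branched maps.

For round spheres as targets the local problem is classical. Calabi
\cite{Ca67} classified the two-spheres, Wallach \cite{Wa} continued germs
of positive curvature, and Bryant \cite{Br} excluded negative curvature.
In \(\mathbb{CP}^n\), Ohnita \cite{Oh} obtained the local classification
when the K\"ahler angle is also constant, and conjectured that this
hypothesis is superfluous. The conjecture was known for pseudo-holomorphic
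curves by Chi and Zheng \cite{CZ} and for \(n=2\) by Kenmotsu and Masuda
\cite{KM}. To our knowledge it has remained open in general, as has the
existence of hyperbolic minimal surfaces in \(\mathbb{CP}^n\) and in
hyperquadrics.

We use the extended solutions of Uhlenbeck \cite{Uh}, the Grassmannian
model of Segal \cite{Se}, and the potentials of Dorfmeister, Pedit, and Wu
\cite{DPW}. Continuing a holomorphic curve by means of its diastasis is
Calabi's idea \cite{Ca53}. For two-spheres in \(U(n)\), Pacheco and Rehman
\cite[Lemma~3.1]{PR} observed that the curve in Segal's model inherits
constant curvature; Lemma~\ref{lem:determinant} is a local form of their
metric identity. Unique factorization of powers of \(1+zw\) is used as in
\cite{JJ1,JJ3,PR}. The pole count in Section~\ref{sec:quadric} is close to
the degree argument of \cite{JJ3} for strongly isotropic spheres.

\noindent\textbf{The mechanism.}
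There are four steps.
\begin{enumerate}
\item The energy density of a harmonic map is
\(\partial\bar\partial\log\tau\), where \(1/\tau\) is a Toeplitz
determinant of the extended solution and \(\tau\) is a sum of squared
moduli of holomorphic functions. Constant curvature determines \(\tau\).
This controls the Taylor coefficients of the holomorphic potential and
continues the map to the complete space form.
\item If \(K<0\), then \(\log\tau\) grows linearly with distance. Along
random branches of a binary tree in the hyperbolic plane, the loops of the
extended solution have an ergodic drift. A nonzero drift makes
\(\log\tau\) grow faster than linearly. A zero drift makes the loops at two
distant vertices uniformly close, and then \(\log\tau\) is too small.
\item For a Hermitian target, \(\tau\) is the product of two determinants,
one for each partial energy. Each factor is a power of \(\tau\), so the
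K\"ahler angle is constant.
\item For a sphere in the quadric, the tension field in the ambient
projective space has a single scalar coefficient. It is a bounded
polynomial, hence constant. The two families correspond to this constant
being zero or not.
\end{enumerate}

Below, \(\mathbb M_K\) is the complete simply connected surface of
curvature \(K\). The Veronese vectors \(V_\ell^{(m)}\), the Bor\r{u}vka
spheres \(X_p\), and the bilinear form \(b\) are recalled in
\S\ref{subsec:quadric}. As in \cite{JJ1}, the quadric carries twice the
induced Fubini--Study metric.

\begin{theorem}[Local classification in hyperquadrics]\label{thm:quadric}
Let \(M\) be a connected, simply connected surface and
\(f:M\to Q_{n-2}\), \(n\geq3\), a minimal immersion of constant Gaussian
curvature \(K\). Then \(K\geq0\) and the K\"ahler angle of \(f\) is
constant. If \(K\neq0\), then \(f=\widehat f\circ\delta\), where
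\(\delta:M\to\mathbb M_K\) is a local isometry and \(\widehat f\) is one of
the following two-spheres.
\begin{enumerate}
\item[(V)] \(\widehat f=[UV_\ell^{(m)}]\), where \(m\geq1\),
\(0\leq\ell\leq m\), and \(U:\mathbb C^{m+1}\to\mathbb C^n\) is a linear
isometric embedding with \(b(UV_\ell^{(m)},UV_\ell^{(m)})\equiv0\). Here
\[
 \boxed{K=\frac{2}{(2\ell+1)m-2\ell^2}.}
\]
\item[(B)] \(\widehat f=[U_1X_p+\mathrm iU_2X_q]\), where \(0\leq p<q\), and
\(U_1:\mathbb R^{2p+1}\to\mathbb R^n\), \(U_2:\mathbb R^{2q+1}\to\mathbb R^n\)
are linear isometric embeddings with orthogonal images. Here
\[
 \boxed{K=\frac{2}{p(p+1)+q(q+1)}.}
\]
\end{enumerate}
Conversely, each of these maps is a minimal immersion with the stated
curvature.
\end{theorem}

By a \emph{standard target} we mean \(U(n)\) with its trace metric, or a
symmetric space of compact type with a positive multiple of its Killing
metric. This includes all irreducible symmetric spaces of compact type and
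all hyperquadrics.

\begin{theorem}[Compact symmetric targets]\label{thm:general}
Let \(N\) be a standard target and \(M\) a connected, simply connected
Riemannian surface of constant curvature \(K\). Let \(f:M\to N\) be a
harmonic map of constant nonzero energy density, for example an isometric
minimal immersion.
\begin{enumerate}
\item[(i)] \(K\geq0\).
\item[(ii)] \(f=\widehat f\circ\delta\), where \(\delta:M\to\mathbb M_K\) is
a local isometry and \(\widehat f:\mathbb M_K\to N\) is harmonic of constant
energy density. If \(K>0\), then \(\widehat f\) is a homothetic minimal
immersion.
\item[(iii)] If \(N\) is Hermitian symmetric, then the partial energy
densities \(|\partial f|^2\) and \(|\bar\partial f|^2\) are both constant.
In particular, a minimal surface of constant curvature in \(N\) has
constant K\"ahler angle.
\end{enumerate}
\end{theorem}

Ohnita's conjecture follows (Corollary~\ref{cor:ohnita}), and so does the
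classification of branched spheres in hyperquadrics
(Corollary~\ref{cor:branched}). For flat minimal surfaces in \(Q_{n-2}\) we
prove continuation to the plane and constancy of the K\"ahler angle, but we
do not list them; see \cite{HJL} for work on the totally real case.

\noindent\textbf{Organization.}
Section~\ref{sec:preliminaries} recalls the model spheres and the loop
group tools. Section~\ref{sec:continuation} proves the determinant identity
and the continuation theorem. Section~\ref{sec:negative} excludes negative
curvature, and Section~\ref{sec:angle} treats the K\"ahler angle.
Section~\ref{sec:quadric} identifies the spheres in the quadric.
Section~\ref{sec:conclusion} completes the proofs and draws the
consequences. Appendix~\ref{app:boruvka} contains a lemma on spherical
harmonics.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{The Hyperquadric and Its Model Spheres}\label{subsec:quadric}

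On \(\mathbb C^n\) put \(b(u,v)=u^{\transp}v\) and
\(\langle u,v\rangle=u^{\transp}\overline v\). The quadric
\(Q_{n-2}\subset\mathbb{CP}^{n-1}\) is given by \(b(u,u)=0\). Its metric is
\(2g_{\mathrm{FS}}\), where \(g_{\mathrm{FS}}\) has holomorphic sectional
curvature \(4\). We write \(\partial=\partial/\partial z\),
\(\bar\partial=\partial/\partial\bar z\), and \(h=1+|z|^2\). The metric
\(\nu h^{-2}|dz|^2\) has curvature \(4/\nu\), and the Laplacian of the unit
sphere is \(\Delta=h^2\partial\bar\partial\).

Let \(f\) map a Riemann surface to \(Q_{n-2}\), and let \(L\) be the
pull-back of the tautological line. A local frame \(s\) of \(L\) is
holomorphic for the induced structure if
\(\langle\bar\partial s,s\rangle=0\). For such a frame set
\[
 Ds=\partial s-(\partial\log\norm s^2)s,\qquad
 \sigma_+=\frac{\norm{Ds}^2}{\norm s^2},\qquad
 \sigma_-=\frac{\norm{\bar\partial s}^2}{\norm s^2}.
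\]
Up to a common constant, \(\sigma_\pm|dz|^2\) are the two partial energy
forms of \(f\), and
\begin{equation}\label{eq:line-curvature}
 \partial\bar\partial\log\norm s^2=\sigma_+-\sigma_-.
\end{equation}
The vector \(\bar\partial Ds+\sigma_+s\) is orthogonal to \(s\) and
represents the tension field of \(f\) in \(\mathbb{CP}^{n-1}\). The normal
space of the quadric corresponds to \(\mathbb C\overline s\).
Differentiating \(b(Ds,s)=0\) gives
\(b(\bar\partial Ds,s)=-b(Ds,\bar\partial s)\). Hence \(f\) is harmonic in
\(Q_{n-2}\) if and only if
\begin{equation}\label{eq:quadric-harmonic}
 \bar\partial Ds+\sigma_+s=-\frac{b(Ds,\bar\partial s)}{\norm s^2}\,\overline s,
\end{equation}
or, equivalently, if \(\bar\partial Ds\in\operatorname{span}(s,\overline s)\).

The Veronese vectors \(V_0^{(m)},\dots,V_m^{(m)}\) arise by Gram--Schmidt
orthogonalization from the successive derivatives of
\(V_0^{(m)}=\bigl(\binom mj^{1/2}z^j\bigr)_{j=0}^m\). The map
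\([V_\ell^{(m)}]\) is minimal in \(\mathbb{CP}^m\) and pulls
\(g_{\mathrm{FS}}\) back to \(((2\ell+1)m-2\ell^2)h^{-2}|dz|^2\).

\begin{theorem}[Projective two-spheres \cite{BO,BJRW}]\label{thm:bjrw}
A conformal minimal immersion \(\mathbb S^2\to\mathbb{CP}^{n-1}\) of constant
curvature has the form \([UV_\ell^{(m)}]\) in a suitable affine coordinate,
for some linear isometric embedding \(U:\mathbb C^{m+1}\to\mathbb C^n\).
\end{theorem}

The Bor\r{u}vka sphere \(X_p:\mathbb S^2\to\mathbb R^{2p+1}\) has as its
components an orthonormal basis of the real spherical harmonics of degree
\(p\), scaled so that \(|X_p|=1\). It is \(SO(3)\)-equivariant, satisfies
\(\Delta X_p=-p(p+1)X_p\), and induces the metric \(2p(p+1)h^{-2}|dz|^2\).
The map \(X_0\) is constant.

\subsection{Symmetric Spaces and Extended Solutions}\label{subsec:extended}

Let \(N\) be a standard target of compact type, with isometry algebra
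\(\mathfrak g\). Its Cartan immersion \(\iota:N\to U(\dim\mathfrak g)\) sends
a point to the action of its geodesic symmetry on \(\mathfrak g\). This map
is homothetic and totally geodesic, and it is a finite covering of a compact
analytic submanifold. For \(N=U(n)\) let \(\iota\) be the identity. A map
\(f\) into \(N\) is harmonic if and only if \(\iota\circ f\) is. Harmonic
maps from Riemann surfaces to these targets are real analytic.

For a map \(\varphi\) from a Riemann surface to \(U(n)\), write
\[
 \tfrac12\varphi^{-1}d\varphi=A\,dz-A^*d\bar z,\qquad e=\tr AA^*.
\]
Up to a constant, \(e|dz|^2\) is the energy form of \(\varphi\). Let
\(\Omega U(n)\) be the group of smooth loops \(\gamma:S^1\to U(n)\) with
\(\gamma(1)=I\), and write \(\lambda=\exp(\mathrm i\theta)\) for the loop
variable. An \emph{extended solution} is a smooth map \(\Phi\) into
\(\Omega U(n)\) such that, for some matrix function \(A\),
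\begin{equation}\label{eq:extended}
 \Phi^{-1}d\Phi=(1-\lambda^{-1})A\,dz-(1-\lambda)A^*d\bar z.
\end{equation}
By \cite[\S2]{Uh}, the value of \(\Phi\) at \(\lambda=-1\) is harmonic.
Conversely, a harmonic map \(\varphi\) on a simply connected domain with
base point \(0\) equals \(\varphi(0)\Phi|_{\lambda=-1}\) for a unique
extended solution with \(\Phi(0)=I\).

Let \(L^+\) be the group of smooth loops in \(GL(n,\mathbb C)\) that extend
holomorphically, with invertible values, to \(|\lambda|<1\). Define
\(L^-_1\) likewise for \(1<|\lambda|\leq\infty\), with value \(I\) at
infinity.

\begin{theorem}[Loop factorizations {\cite[Theorems~8.1.1--8.1.2]{PS}}]
\label{thm:factorization}
Multiplication is a diffeomorphism from \(\Omega U(n)\times L^+\) onto the
group of smooth loops in \(GL(n,\mathbb C)\). It is also a diffeomorphism
from \(L^-_1\times L^+\) onto an open neighbourhood of \(I\) in that group.
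\end{theorem}

Put \(\varepsilon=\operatorname{sign}K\). Each point of \(\mathbb M_K\) is
the origin of a \emph{centred coordinate} \(z\), in which the metric is a
multiple of \((1+\varepsilon|z|^2)^{-2}|dz|^2\). Its range \(\mathcal U\) is
the unit disc if \(\varepsilon=-1\) and \(\mathbb C\) otherwise. It covers
\(\mathbb M_K\), except for the antipode when \(K>0\). Constant nonzero
energy density means that
\begin{equation}\label{eq:model-energy}
 e=\frac{\nu}{(1+\varepsilon|z|^2)^2}=\partial\bar\partial\log\kappa(|z|^2),
 \qquad
 \kappa(t)=\begin{cases}
 (1+t)^\nu,&\varepsilon=1,\\
 \exp(\nu t),&\varepsilon=0,\\
 (1-t)^{-\nu},&\varepsilon=-1,
 \end{cases}
\end{equation}
for some real number \(\nu>0\).

\subsection{Toeplitz Determinants}

Let \(\cH=L^2(S^1,\mathbb C^n)\), with the measure \(d\theta/2\pi\). Let
\(\cH_+\) and \(\cH_-\) be the closed spans of the nonnegative and the
negative Fourier modes, with projections \(P_\pm\). For matrix functions
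on \(S^1\), the norm \(\norm{\cdot}_2\) is formed with the Hilbert--Schmidt
norm and \(\norm{\cdot}_\infty\) with the operator norm. A dot denotes
\(d/d\theta\).

A \(C^1\) matrix function \(\gamma\), with Fourier coefficients
\(\widehat\gamma_k\), acts on \(\cH\) by multiplication. Its Hankel operator
\(\Gamma_\gamma=P_+\gamma P_-\) satisfies
\begin{equation}\label{eq:hankel}
 \norm{\Gamma_\gamma}_{\HS}^2
 =\sum_{k>0}k\norm{\widehat\gamma_k}_{\HS}^2
 \leq\norm\gamma_2\norm{\dot\gamma}_2.
\end{equation}
For a \(C^1\) loop in \(U(n)\), define
\begin{equation}\label{eq:diastasis}
 \mathsf C_\gamma=P_+\gamma P_+\gamma^{-1}|_{\cH_+}
 =I-\Gamma_\gamma\Gamma_\gamma^*,\qquad
 \cD(\gamma)=-\log\det\mathsf C_\gamma\in[0,\infty].
\end{equation}
Thus \(\mathsf C_\gamma\) is the compression to \(\cH_+\) of the orthogonal
projection onto \(\gamma\cH_+\). By \eqref{eq:hankel}, the Fredholm
determinant \(\det\mathsf C_\gamma\) is continuous in the \(C^1\) topology.

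\begin{lemma}[Loops near the identity]\label{lem:near-identity}
If \(\norm{\gamma-I}_\infty\leq1/2\), then
\(\cD(\gamma)\leq2\sqrt n\,\norm{\dot\gamma}_2\).
\end{lemma}

\begin{proof}
The operator \(\Gamma_\gamma=P_+(\gamma-I)P_-\) has norm at most \(1/2\).
Since \(-\log(1-x)\leq2x\) on \([0,1/4]\), we get
\(\cD(\gamma)\leq2\norm{\Gamma_\gamma}_{\HS}^2\). Now use \eqref{eq:hankel}
and \(\norm\gamma_2=\sqrt n\).
\end{proof}

\section{The Determinant Identity and Analytic Continuation}
\label{sec:continuation}

We first show that \(\cD(\Phi)\) is a potential for the energy form. This
needs no curvature assumption.

\begin{lemma}[Determinant identity]\label{lem:determinant}
Let \(\Phi\) be an extended solution with \(\Phi(0)=I\). Near \(0\), the
space \(\Phi(z)\cH_+\) is the graph of a Hilbert--Schmidt operator
\(T(z):\cH_+\to\cH_-\), holomorphic in \(z\), with \(T(0)=0\). The vector
\(\psi=(1,T,\Lambda^2T,\dots)\) is a holomorphic map into a Hilbert space,
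and
\begin{equation}\label{eq:determinant}
 \exp\cD(\Phi)=\det(I+T^*T)=\norm\psi^2,\qquad
 \boxed{\partial\bar\partial\log\norm\psi^2=e.}
\end{equation}
\end{lemma}

\begin{proof}
Write \(\Phi=\left(\begin{smallmatrix}a&\Gamma\\c&d\end{smallmatrix}\right)\)
on \(\cH_+\oplus\cH_-\). The off-diagonal blocks are smooth in \(z\) for the
Hilbert--Schmidt norm, and \(a,d\) are invertible near \(0\). Put
\(T=ca^{-1}\). Multiplication by \(-(1-\lambda)A^*\) preserves \(\cH_+\);
call its restriction \(\mathsf m\). Then \eqref{eq:extended} gives
\(\bar\partial a=a\mathsf m\) and \(\bar\partial c=c\mathsf m\), so
\(\bar\partial T=0\). The identity \(\Phi^*\Phi=I\) gives
\[
 \Gamma=-T^*d,\qquad (I+T^*T)^{-1}=aa^*=\mathsf C_\Phi,\qquad
 (I+TT^*)^{-1}=dd^*.
\]
Together with the expansion
\(\det(I+T^*T)=\sum_j\norm{\Lambda^jT}_{\HS}^2\), this proves the first part
of \eqref{eq:determinant}. The components of \(\psi\) are holomorphic and
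\(\norm\psi\) is locally bounded, so \(\psi\) is holomorphic.

Differentiating the determinant twice gives
\[
 \partial\bar\partial\log\det(I+T^*T)
 =\tr\bigl((I+T^*T)^{-1}(\partial T)^*(I+TT^*)^{-1}\partial T\bigr)
 =\norm{d^*(\partial T)a}_{\HS}^2.
\]
Moreover,
\[
 d^*(\partial T)a=d^*\partial c+\Gamma^*\partial a
 =P_-\Phi^{-1}\partial\Phi\,P_+=P_-(1-\lambda^{-1})AP_+.
\]
This operator sends a constant vector \(v\) to \(-\lambda^{-1}Av\) and
kills \(\lambda\cH_+\). Its squared Hilbert--Schmidt norm is \(e\).
\end{proof}

We call the holomorphic function
\(\tau(z,w)=\langle\psi(z),\psi(\bar w)\rangle\) the \emph{kernel} of
\(\Phi\). Since \(T(0)=0\), it equals \(1\) on both coordinate axes. The
Taylor series of \(\log\tau\) therefore has only mixed terms, so it is
determined by \(e\). In particular, \eqref{eq:model-energy} implies
\(\tau(z,w)=\kappa(zw)\). The next lemma is Calabi's coefficient argument
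\cite{Ca53}.

\begin{lemma}[Coefficient comparison]\label{lem:calabi}
Let \(\psi=\sum_j\psi_jz^j\) be a holomorphic germ with values in a Hilbert
space and with \(\norm\psi^2=\kappa(|z|^2)\). Then the \(\psi_j\) are
mutually orthogonal, and \(\psi\) extends holomorphically to \(\mathcal U\)
with the same norm formula. If \(\varepsilon=1\), then \(\nu\) is an integer
and \(\psi\) is a polynomial of degree \(\nu\).
\end{lemma}

\begin{proof}
Write \(\kappa(t)=\sum_j\kappa_jt^j\). Comparing coefficients shows that the
\(\psi_j\) are orthogonal and \(\norm{\psi_j}^2=\kappa_j\). If
\(\varepsilon\leq0\), the series for \(\psi\) therefore converges on
\(\mathcal U\). If \(\varepsilon=1\), then \(\binom\nu j\geq0\) for all
\(j\). This forces \(\nu\) to be an integer, and then \(\psi_j=0\) for
\(j>\nu\).
\end{proof}

\begin{proposition}[Continuation of the extended solution]
\label{prop:continuation}
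Let \(\Phi\) be a germ of an extended solution with \(\Phi(0)=I\) that
satisfies \eqref{eq:model-energy}. Then \(\Phi\) continues to an extended
solution on \(\mathcal U\) satisfying \eqref{eq:model-energy}, and \(T\)
continues holomorphically to \(\mathcal U\). For all \(z\in\mathcal U\),
\begin{equation}\label{eq:global-diastasis}
 \Phi(z)\cH_+=\operatorname{graph}T(z),\qquad
 \cD(\Phi(z))=\log\kappa(|z|^2).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:calabi}, \(\psi\) and its component \(T\) extend to
\(\mathcal U\), and \(\det(I+T^*T)=\kappa(|z|^2)\) there.

Near \(0\), factor \(\Phi=\Phi_-\Phi_+\) with \(\Phi_-\in L_1^-\) and
\(\Phi_+\in L^+\). Put \(g=\Phi_+|_{\lambda=0}\). In the identity
\begin{equation}\label{eq:gauge}
 \Phi_-^{-1}d\Phi_-=\Phi_+(\Phi^{-1}d\Phi)\Phi_+^{-1}-d\Phi_+\,\Phi_+^{-1},
\end{equation}
the left side has only negative Fourier modes. The only negative mode on
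the right is \(\lambda^{-1}\eta\,dz\), where \(\eta=-gAg^{-1}\). Comparing
the negative modes, and then the constant \(d\bar z\)-terms, gives
\begin{equation}\label{eq:potential}
 d\Phi_-=\lambda^{-1}\Phi_-\eta\,dz,\qquad\bar\partial g=-gA^*.
\end{equation}
Write \(\Phi_-=I+\sum_{k\geq1}F_k(z)\lambda^{-k}\), so that
\(\eta=\partial F_1\). Since \(\Phi_-\cH_+=\Phi\cH_+\) is the graph of
\(T\), we have \(Tv=(\Phi_--I)v\) for constant vectors \(v\). Thus every
\(F_k\) is a block of \(T\). In particular, \(\eta\) extends
holomorphically to \(\mathcal U\).

The linear equation for \(\Phi_-\) in \eqref{eq:potential} now continues
\(\Phi_-\) holomorphically to \(\mathcal U\). By
Theorem~\ref{thm:factorization}, \(\Phi_-=\Phi\Phi_+^{-1}\) on
\(\mathcal U\) with smooth factors \(\Phi\in\Omega U(n)\) and
\(\Phi_+\in L^+\). By uniqueness they agree with the old factors near
\(0\). Equation~\eqref{eq:gauge} shows that \(\Phi^{-1}d\Phi\) has no mode
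below \(\lambda^{-1}\), and that this mode has type \((1,0)\). The form is
skew-Hermitian and vanishes at \(\lambda=1\), so it has the shape
\eqref{eq:extended}. Equation~\eqref{eq:model-energy} persists by
analyticity.

Finally, the holomorphic operator identities
\[
 P_-\Phi_-P_+=TP_+\Phi_-P_+,\qquad P_-\Phi_-^{-1}(I+T)P_+=0
\]
hold near \(0\), hence on \(\mathcal U\). They say that
\(\Phi\cH_+=\Phi_-\cH_+\) is the graph of \(T\). The compression to
\(\cH_+\) of the projection onto this graph is \((I+T^*T)^{-1}\), which
proves \eqref{eq:global-diastasis}.
\end{proof}

\begin{corollary}[Continuation of the map]\label{cor:continuation}
For every real \(K\), a harmonic map of constant nonzero energy density
from a small disc in \(\mathbb M_K\) to a standard target \(N\) extends to
such a map on \(\mathbb M_K\).
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:continuation} to the composition with
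\(\iota\). For \(K\leq0\) this continues the composition to
\(\mathbb M_K\). For \(K>0\), use two different centres in the disc. The two
continuations agree on the connected, twice punctured sphere by
analyticity, and their domains cover \(\mathbb M_K\). Again by analyticity,
the continued map takes values in \(\iota(N)\). It lifts to \(N\) because
\(\mathbb M_K\) is simply connected.
\end{proof}

\section{Trees of Loops and Negative Curvature}\label{sec:negative}

For \(K<0\), formula \eqref{eq:global-diastasis} makes \(\cD\) grow linearly
with hyperbolic distance. We show that loops in a fixed group \(U(n)\)
cannot behave in this way along a whole binary tree.

For a \(C^1\) loop in \(U(n)\) put
\(J(\gamma)=-\mathrm i\dot\gamma\gamma^{-1}\). This matrix function is
Hermitian, the mean of its trace is the winding number of \(\det\gamma\),
and
\begin{equation}\label{eq:cocycle}
 J(\gamma_1\gamma_2)=J(\gamma_1)+\gamma_1J(\gamma_2)\gamma_1^{-1}.
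\end{equation}
The first lemma is a semiclassical estimate. A nonzero limit of
\(J(\gamma_r)/r\) makes on the order of \(r\) directions in \(\cH_+\)
almost orthogonal to \(\gamma_r\cH_+\).

\begin{lemma}[Nonzero drift]\label{lem:drift}
Let \(\gamma_r\) be null-homotopic \(C^1\) loops in \(U(n)\), indexed by a
sequence of integers \(r\to\infty\). Suppose that the functions
\(\Theta_r=J(\gamma_r)/r\) are uniformly bounded and converge in \(L^2\) to
\(\Theta\neq0\). Then \(\cD(\gamma_r)/r\to\infty\).
\end{lemma}

\begin{proof}
The mean of \(\tr\Theta\) is zero. Hence there is \(\alpha>0\) such that
\(\Theta(\theta)\) has an eigenvalue at least \(2\alpha\) on a set of
positive measure. Choose a unit vector \(v\in\mathbb C^n\) for which
\[
 u(\theta)=\mathbf 1_{[2\alpha,\infty)}(\Theta(\theta))\,v
\]
is nonzero in \(\cH\). Note that \(|u|\leq1\) pointwise. Let \(I_r\) be the
set of integers in \([\alpha r/2,\alpha r]\), and put
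\(\Pi_r=\gamma_rP_+\gamma_r^{-1}\). We claim that
\begin{equation}\label{eq:escape}
 \max_{k\in I_r}\norm{\Pi_r(\lambda^ku)}\longrightarrow0.
\end{equation}

Let \(\mathsf D=-\mathrm i\,d/d\theta\). Then
\(P_+=\mathbf 1_{[0,\infty)}(\mathsf D)\) and
\(\gamma\mathsf D\gamma^{-1}=\mathsf D-J(\gamma)\). Therefore
\[
 \lambda^{-k}\Pi_r\lambda^k=\mathbf 1_{[0,\infty)}(\mathsf B_{r,k}),
 \qquad\mathsf B_{r,k}=\frac{\mathsf D+k}r-\Theta_r.
\]
It suffices to prove \eqref{eq:escape} along subsequences with
\(k=k_r\in I_r\) and \(k_r/r\to x\leq\alpha\). Trigonometric polynomials
form a common core for the self-adjoint operators \(\mathsf B_{r,k_r}\) and
the bounded operator \(x-\Theta\). On each trigonometric polynomial the
former converge to the latter. Consequently
\(\chi(\mathsf B_{r,k_r})\to\chi(x-\Theta)\) strongly for every bounded
continuous function \(\chi\) \cite[Theorems~VIII.25(a), VIII.20(b)]{RS}.
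Take \(\chi=1\) on \([0,\infty)\) and \(\chi=0\) on \((-\infty,-\alpha]\).
Then \(\chi(x-\Theta)u=0\), and
\(\norm{\Pi_r(\lambda^{k_r}u)}\leq\norm{\chi(\mathsf B_{r,k_r})u}\to0\).
This proves the claim.

Put \(u_k=P_+(\lambda^ku)\). We have \(\norm{u_k-\lambda^ku}\to0\) as
\(k\to\infty\). Hence, uniformly for \(k\in I_r\),
\[
 \norm{u_k}\to\norm u>0,\qquad
 \langle\mathsf C_{\gamma_r}u_k,u_k\rangle=\norm{\Pi_ru_k}^2\to0.
\]
Since \(|u|\leq1\), Bessel's inequality gives
\(\sum_k|\langle y,u_k\rangle|^2\leq\norm y^2\) for every \(y\in\cH_+\). We
may assume that \(\cD(\gamma_r)\) is finite. Apply the last inequality to
an eigenbasis of the positive operator \(-\log\mathsf C_{\gamma_r}\), and
then use Jensen's inequality:
\[
 \cD(\gamma_r)
 \geq\sum_{k\in I_r}\langle(-\log\mathsf C_{\gamma_r})u_k,u_k\rangle
 \geq\sum_{k\in I_r}\norm{u_k}^2
 \log\frac{\norm{u_k}^2}{\langle\mathsf C_{\gamma_r}u_k,u_k\rangle}.
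\]
There are at least \(\alpha r/2-1\) terms, and they tend to infinity
uniformly.
\end{proof}

When the drift vanishes, there are few loops up to uniform approximation.
The following is an elementary case of the entropy estimates of Birman and
Solomjak \cite{BS}.

\begin{lemma}[Counting slow loops]\label{lem:counting}
Let \(C_1>0\) and \(\beta_r\to0\). The \(C^1\) loops in \(U(n)\) with
\(\norm{\dot\gamma}_\infty\leq C_1r\) and
\(\norm{\dot\gamma}_2\leq\beta_rr\) can be divided into \(\exp(o(r))\)
classes, each of diameter at most \(1/2\) for \(\norm\cdot_\infty\).
\end{lemma}

\begin{proof}
Distances in \(U(n)\) are taken in the operator norm. Fix a finite
\(1/20\)-net \(\mathcal N\subset U(n)\). Take \(m=\lceil40\pi C_1r\rceil\)
equally spaced points of \(S^1\). Between consecutive points, \(\gamma\)
moves by at most \(1/20\). Mark the first point. Then repeatedly mark the
next point at which \(\gamma\) differs by more than \(1/20\) from its value
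at the latest mark. The length of \(\gamma\) is at most \(2\pi\beta_rr\), so
there are at most \(j_r=1+40\pi\beta_rr\) marks.

Record the marked points and, for each, a point of \(\mathcal N\) nearest to
the value of \(\gamma\). This record determines a step function within
\(3/20\) of \(\gamma\). Loops with the same record are therefore within
\(1/2\) of each other. The number of records is at most
\(\sum_{j\leq j_r}\binom mj|\mathcal N|^j\). This is \(\exp(o(r))\), because
\(m=O(r)\) and \(j_r=o(r)\).
\end{proof}

In the rest of this section, \(u,w,w'\) denote finite words in the letters
\(0,1\), and \(|w|\) is the length of \(w\).

\begin{proposition}[No tree of linear growth]\label{prop:tree}
Let \(\mathcal K\subset C^1(S^1,U(n))\) be a compact set of null-homotopic
loops, and let \(c,C>0\). There is no family of loops \(\gamma=(\gamma_w)\)
with \(\gamma_\varnothing=I\) such that, for all words \(u,w,w'\),
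\begin{enumerate}
\item[(a)] \(\gamma_w^{-1}\gamma_{wi}\in\mathcal K\) for \(i=0,1\);
\item[(b)] \(\cD(\gamma_u^{-1}\gamma_{uw})\leq C|w|\);
\item[(c)] \(\cD(\gamma_{u0w}^{-1}\gamma_{u1w'})\geq c|w|-C\) whenever
\(|w|=|w'|\).
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the set \(\mathcal X\) of all such families is nonempty.

\smallskip
\noindent\emph{1. A stationary measure.}
A family is determined by the loops in (a), and the conditions (b), (c) are
closed. Thus \(\mathcal X\) is a closed subset of a countable power of
\(\mathcal K\), hence compact and metrizable. The shifts
\((S_i\gamma)_w=\gamma_i^{-1}\gamma_{iw}\), \(i=0,1\), are continuous maps
of \(\mathcal X\) into itself. By the Markov--Kakutani theorem there is a
probability measure \(\mu\) on \(\mathcal X\) with
\(\mu=\frac12\bigl((S_0)_*\mu+(S_1)_*\mu\bigr)\). Give
\(\mathcal Y=\mathcal X\times\{0,1\}^{\mathbb N}\) the product of \(\mu\)
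and the fair coin-tossing measure. This measure is preserved by
\[
 S(\gamma,\omega_1\omega_2\cdots)=(S_{\omega_1}\gamma,\omega_2\omega_3\cdots).
\]

\smallskip
\noindent\emph{2. The drift vanishes.}
On square-integrable matrix functions on \(\mathcal Y\times S^1\), define an
isometry \(\mathsf V\) by
\[
 (\mathsf V\xi)(\gamma,\omega,\theta)
 =\gamma_{\omega_1}(\theta)\,\xi(S(\gamma,\omega),\theta)\,
  \gamma_{\omega_1}(\theta)^{-1}.
\]
With \(\xi_0=J(\gamma_{\omega_1})\), the identity \eqref{eq:cocycle} gives
\[
 J(\gamma_{\omega_1\cdots\omega_r})=\sum_{k=0}^{r-1}\mathsf V^k\xi_0.
\]
Also \(\norm{\dot\gamma_w}_\infty\leq C_1|w|\), with \(C_1\) depending only
on \(\mathcal K\). By von Neumann's mean ergodic theorem,
\(J(\gamma_{\omega_1\cdots\omega_r})/r\) converges in
\(L^2(\mathcal Y\times S^1)\) to a function \(\Theta\). Along a subsequence
it converges in \(L^2(S^1)\) for almost every \((\gamma,\omega)\).
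Lemma~\ref{lem:drift} and (b) then force \(\Theta=0\) almost everywhere.
Hence there are positive numbers \(\beta_r\to0\) with
\begin{equation}\label{eq:zero-drift}
 \int_{\mathcal X}2^{-r}\sum_{|w|=r}\norm{\dot\gamma_w}_2^2\,d\mu(\gamma)
 \leq\tfrac12\beta_r^2r^2.
\end{equation}

\smallskip
\noindent\emph{3. Two distant loops are close.}
For each \(r\), choose \(\gamma\in\mathcal X\) at which the integrand in
\eqref{eq:zero-drift} is at most the right side. At least \(2^{r-1}\) words
of length \(r\) then satisfy \(\norm{\dot\gamma_w}_2\leq\beta_rr\). For
large \(r\), more than \(2^{\lceil r/2\rceil}\) of these words give loops in
a single class of Lemma~\ref{lem:counting}. They cannot all share their
first \(\lfloor r/2\rfloor\) letters. So two of them have the form \(u0w\)
and \(u1w'\) with \(|w|=|w'|\geq r/2\). The loop
\(\zeta=\gamma_{u0w}^{-1}\gamma_{u1w'}\) satisfies
\(\norm{\zeta-I}_\infty\leq1/2\) and \(\norm{\dot\zeta}_2\leq2\beta_rr\). By
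(c) and Lemma~\ref{lem:near-identity},
\[
 \tfrac12cr-C\leq\cD(\zeta)\leq4\sqrt n\,\beta_rr.
\]
This fails for large \(r\).
\end{proof}

\begin{theorem}[Exclusion of negative curvature]\label{thm:negative}
If \(K<0\), no nonempty open subset of \(\mathbb M_K\) admits a harmonic map
of constant nonzero energy density into a standard target.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:continuation} and composition with \(\iota\), we may
assume that the map is defined on all of \(\mathbb M_K\) and takes values in
\(U(n)\). Let \(\Phi\) be an extended solution. Identify \(\mathbb M_K\)
with the upper half-plane, and let \(\rho\) be the distance for the metric
of curvature \(-1\). For a point \(x\), the extended solution based at
\(x\) is \(\Phi(x)^{-1}\Phi\). In a coordinate centred at \(x\) we have
\(|z|=\tanh(\rho(x,\cdot)/2)\), and the constant \(\nu\) does not depend on
\(x\). Thus \eqref{eq:global-diastasis} gives, for all \(x,y\),
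\begin{equation}\label{eq:hyperbolic-diastasis}
 \cD(\Phi(x)^{-1}\Phi(y))
 =2\nu\log\cosh\frac{\rho(x,y)}2
 =\nu\log\Bigl(1+\frac{|x-y|^2}{4\operatorname{Im}x\operatorname{Im}y}\Bigr).
\end{equation}
For a word \(w=w_1\cdots w_r\), put
\[
 x_w=\sum_{k=1}^r2w_k3^{-k}+3^{-r}\mathrm i,\qquad
 \gamma_w=\Phi(x_\varnothing)^{-1}\Phi(x_w).
\]
The distance \(\rho(x_w,x_{wi})\) depends only on \(i\). The loop
\(\gamma_w^{-1}\gamma_{wi}\) is obtained by integrating \eqref{eq:extended}
along the geodesic from \(x_w\) to \(x_{wi}\), and the form \(A\,dz\) has
constant norm. These loops are therefore null-homotopic, and they extend
holomorphically to \(1/2<|\lambda|<2\) with a uniform bound. By Cauchy's
estimates their closure \(\mathcal K\) in \(C^1\) is compact. This is
condition (a) of Proposition~\ref{prop:tree}.

The expression in \eqref{eq:hyperbolic-diastasis} is at most
\(\nu\rho(x,y)\), so the triangle inequality gives (b). If \(|w|=|w'|\), the
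real parts of \(x_{u0w}\) and \(x_{u1w'}\) differ by at least
\(3^{-|u|-1}\), and both imaginary parts equal \(3^{-|u|-1-|w|}\). Hence
\[
 \cD(\gamma_{u0w}^{-1}\gamma_{u1w'})\geq\nu\log(9^{|w|}/4),
\]
which is (c). This contradicts Proposition~\ref{prop:tree}.
\end{proof}

\section{Factorization of the Kernel and the K\"ahler Angle}
\label{sec:angle}

For a Hermitian target, the spectral parameter can be attached to either
half of the differential separately.

\begin{lemma}[Two extended solutions]\label{lem:two-solutions}
Let \(f\) be a harmonic map from a disc into a Hermitian standard target.
There are extended solutions \(\Phi^{(+)},\Phi^{(-)}\), equal to \(I\) at
\(0\), whose energy forms \(e_\pm|dz|^2\) are the two partial energy forms
of \(f\), up to a common positive constant.
\end{lemma}

\begin{proof}
Write the target as \(G/G_0\), with \(G\subset U(n)\) through the adjoint
representation. Let \(\mathfrak g=\mathfrak g_0\oplus\mathfrak p\) be the
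symmetric decomposition and
\(\mathfrak p^{\mathbb C}=\mathfrak p^+\oplus\mathfrak p^-\) the
decomposition into types. The spaces \(\mathfrak p^\pm\) are abelian and
\(G_0\)-invariant, and \(X\mapsto X^*\) interchanges them. After an isometry
of the target, \(f\) has a lift \(F\) to \(G\) with \(F(0)=I\). Write
\[
 F^{-1}dF=\omega+(B_++B_-)\,dz-(B_+^*+B_-^*)\,d\bar z,
\]
where \(\omega\) is \(\mathfrak g_0\)-valued and \(B_\pm\in\mathfrak p^\pm\).
Up to a common constant, the partial energy forms are \(e_\pm|dz|^2\) with
\(e_\pm=\tr B_\pm B_\pm^*\). The harmonic map equation is
\(\bar\partial B+[\omega(\bar\partial),B]=0\) for \(B=B_++B_-\). By
invariance of \(\mathfrak p^\pm\), it holds for \(B_+\) and \(B_-\)
separately.

For \(|\lambda|=1\), consider the skew-Hermitian form
\[
 \omega_\lambda=\omega+(\lambda^{-1}B_++B_-)\,dz-(\lambda B_+^*+B_-^*)\,d\bar z.
\]
The \(\mathfrak p\)-part of its curvature vanishes by the two equations
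just obtained and their adjoints. The \(\mathfrak g_0\)-part is independent
of \(\lambda\), because \([B_+,B_-^*]=[B_-,B_+^*]=0\), and it vanishes at
\(\lambda=1\). Hence \(\omega_\lambda=F_\lambda^{-1}dF_\lambda\) with
\(F_\lambda(0)=I\) and \(F_1=F\). The map \(\Phi^{(+)}=F_\lambda F^{-1}\)
satisfies \eqref{eq:extended} with \(A=-FB_+F^{-1}\). Interchanging \(B_+\)
and \(B_-\) gives \(\Phi^{(-)}\).
\end{proof}

\begin{proposition}[Constant partial energies]\label{prop:angle}
Let \(K\geq0\), and let \(f\) be a harmonic map of constant nonzero energy
density from \(\mathbb M_K\) to a Hermitian standard target. Then both
partial energy densities of \(f\) are constant.
\end{proposition}

\begin{proof}
Work in a centred coordinate. Let \(\psi_\pm\) and \(\tau_\pm\) be the
vectors and kernels attached to \(\Phi^{(\pm)}\) in
Section~\ref{sec:continuation}. The sum \(e_++e_-\) has the form
\eqref{eq:model-energy}, and both kernels equal \(1\) on the axes. By
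\eqref{eq:determinant},
\begin{equation}\label{eq:kernel-product}
 \tau_+(z,w)\,\tau_-(z,w)=\kappa(zw).
\end{equation}
Thus Lemma~\ref{lem:calabi} applies to \(\psi_+\otimes\psi_-\). Each factor
has first component \(1\), so the other factor occurs among the components
of the tensor product. It follows that \(\psi_\pm\) are entire, that
\(\norm{\psi_\pm}^2\leq\kappa(|z|^2)\), and that \(\psi_\pm\) are polynomials
when \(K>0\). In particular \eqref{eq:kernel-product} holds on
\(\mathbb C^2\).

If \(K>0\), the \(\tau_\pm\) are polynomials whose product is a power of the
irreducible polynomial \(1+zw\). Hence \(\tau_\pm=(1+zw)^{\nu_\pm}\).

If \(K=0\), the \(\tau_\pm\) have no zeros, so they have entire logarithms
vanishing on the axes. The Cauchy--Schwarz inequality gives
\[
 \operatorname{Re}\log\tau_\pm(z,w)\leq\tfrac\nu2(|z|^2+|w|^2).
\]
By the Borel--Carath\'eodory inequality on lines through the origin,
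\(\log\tau_\pm\) is a polynomial of degree at most two. Since it vanishes on
the axes, it equals \(\nu_\pm zw\).

In both cases \eqref{eq:determinant} gives
\(e_\pm=\nu_\pm(1+\varepsilon|z|^2)^{-2}\).
\end{proof}

\section{Rational Frames and Rigidity in the Hyperquadric}
\label{sec:quadric}

In this section \(K>0\) and \(z\) is a centred coordinate. We use the ring
\[
 \mathcal R=\mathbb C[z,\bar z,h^{-1}].
\]
It is closed under conjugation and differentiation, and \(h=1+z\bar z\) is
prime in \(\mathbb C[z,\bar z]\).

\begin{lemma}[A rational holomorphic gauge]\label{lem:rational-gauge}
Let \(\varphi:\mathbb S^2\to U(n)\) be harmonic of constant nonzero energy
density. There is a map \(g:\mathbb C\to GL(n,\mathbb C)\) with
\(\bar\partial g=-gA^*\) such that the entries of \(g\) and \(g^{-1}\) lie in
\(\mathcal R\).
\end{lemma}

\begin{proof}
We use the notation from the proof of Proposition~\ref{prop:continuation};
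the equations \eqref{eq:potential} hold on \(\mathbb C\). By
Lemma~\ref{lem:calabi}, \(T\) and its blocks \(F_k\) are polynomials in
\(z\) of degree at most \(\nu\). On the other hand,
\(\partial F_k=F_{k-1}\eta\) and \(F_k(0)=0\) give \(F_k=O(z^k)\). Hence
\(F_k=0\) for \(k>\nu\), and \(\Phi_-\) is a polynomial in
\(z,\lambda^{-1}\). Its determinant \(\exp(\lambda^{-1}\tr F_1)\) is then a
polynomial, so it equals \(1\). Thus \(\Phi_-^{-1}\) is also a polynomial
in \(z,\lambda^{-1}\).

Let \(r\) bound the degrees of \(\Phi_-^{\pm1}\) in \(\lambda^{-1}\). The
space \(W=\Phi\cH_+=\Phi_-\cH_+\) satisfies
\(\lambda^r\cH_+\subset W\subset\lambda^{-r}\cH_+\). So \(T\) has only
finitely many nonzero entries in the Fourier basis. Since
\(\det(I+T^*T)=h^\nu\), the orthogonal projection
\[
 P=\begin{pmatrix}I\\T\end{pmatrix}(I+T^*T)^{-1}
   \begin{pmatrix}I&T^*\end{pmatrix}
\]
onto \(W\) has entries in \(\mathcal R\).

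The columns of \(\Phi\) form an orthonormal basis of \(W\ominus\lambda W\).
Hence \(\Phi=\sum_{|j|\leq r}\widehat\Phi_j\lambda^j\), and the \((j,k)\)
Fourier block of \(P-\lambda P\lambda^{-1}\) is
\(\widehat\Phi_j\widehat\Phi_k^*\). Summing over \(k\) and using
\(\sum_k\widehat\Phi_k=I\) shows that \(\widehat\Phi_j\) has entries in
\(\mathcal R\). The same is then true of the Fourier coefficients of
\(\Phi_+=\Phi_-^{-1}\Phi\) and \(\Phi_+^{-1}=\Phi^*\Phi_-\). Their constant
terms are \(g\) and \(g^{-1}\).
\end{proof}

\begin{proposition}[The two families]\label{prop:two-families}
A homothetic minimal immersion \(f\) of the round two-sphere into
\(Q_{n-2}\) is of type \textup{(V)} or \textup{(B)}.
\end{proposition}

\begin{proof}
\emph{1. A rational frame.}
By Proposition~\ref{prop:angle}, \(\sigma_\pm=a_\pm h^{-2}\) with constants
\(a_\pm\geq0\). Integrating the curvature \eqref{eq:line-curvature} shows
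that \(k=a_+-a_-\) is the integer \(-\deg L\). For a holomorphic frame \(s\)
of \(L\) over \(\mathbb C\), the function \(\log\norm s^2-k\log h\) is
harmonic. After multiplying \(s\) by the exponential of an entire function,
we may assume that \(\norm s^2=h^k\).

Let \(\Pi\) be the orthogonal projection onto \(L\oplus\overline L\), and
put \(\varphi=2\Pi-I\). This is the composition of \(f\) with the totally
geodesic homothetic immersion \(Q_{n-2}\to G(2,n;\mathbb R)\to U(n)\), so
Lemma~\ref{lem:rational-gauge} applies. Here
\(-A^*=(2\Pi-I)\bar\partial\Pi\) and
\((\bar\partial\Pi)s=(I-\Pi)\bar\partial s\). Therefore
\[
 \bar\partial(gs)=g(\bar\partial s-A^*s)=g\,\Pi\bar\partial s=0,
\]
because \(\langle\bar\partial s,s\rangle=0\) and \(b(\bar\partial s,s)=0\).
The entire vector function \(gs\) has polynomial growth, so it is a
polynomial. Hence \(s\in\mathcal R^n\).

\smallskip
\noindent\emph{2. The normal coefficient is constant.}
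Equation~\eqref{eq:quadric-harmonic} reads
\begin{equation}\label{eq:eigen}
 h^2\bar\partial Ds+a_+s=t\,\overline s,\qquad
 t=-h^{2-k}\,b(Ds,\bar\partial s)\in\mathcal R,
\end{equation}
where \(Ds=\partial s-k\bar zh^{-1}s\). By the Cauchy--Schwarz inequality,
\(|t|^2\leq a_+a_-\). Write \(s=h^ju\), where \(j\in\mathbb Z\) and \(u\) is
a polynomial vector not divisible by \(h\). Each of \(D\) and
\(\bar\partial\) lowers the power of \(h\) by at most one. So the left side
of \eqref{eq:eigen} is \(h^j\) times a polynomial vector, and
\(t\overline u\) is a polynomial vector. Since the prime \(h\) does not
divide \(\overline u\), the function \(t\) is a polynomial in \(z,\bar z\).
It is bounded on \(\mathbb C\), hence constant.

\smallskip
\noindent\emph{3. The case \(t=0\).}
Then \(f\) is minimal in \(\mathbb{CP}^{n-1}\). By
Theorem~\ref{thm:bjrw}, it is of type (V).

\smallskip
\noindent\emph{4. The case \(t\neq0\).}
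Dividing \(b(Ds,\bar\partial s)|dz|^2\) by the round metric defines a
smooth section of \(L^{-2}\) on \(\mathbb S^2\). It has constant nonzero
length on \(\mathbb C\), and hence everywhere. Thus \(\deg L=0\) and
\(k=0\). The bundle \(L\) is flat, and \(s\) is a parallel unit section, so
\(s\) extends smoothly to \(\mathbb S^2\). After multiplying \(s\) by a
constant phase we may assume that \(t>0\).

Write \(s=(x+\mathrm iy)/\sqrt2\) with \(x,y\) real. The equations
\(\norm s=1\), \(b(s,s)=0\), \(\langle ds,s\rangle=0\), and \eqref{eq:eigen}
become
\begin{gather*}
 |x|=|y|=1,\qquad x\cdot y=0,\qquad dx\cdot y=0,\\
 \Delta x=-(a_+-t)x,\qquad\Delta y=-(a_++t)y.
\end{gather*}
The components of \(x\) and \(y\) are therefore spherical harmonics of
degrees \(p<q\). So \(x=U_1X_p\) and \(y=U_2X_q\) for real matrices
\(U_1,U_2\). Apply Lemma~\ref{lem:boruvka} to the bilinear forms with
matrices
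\[
 U_1^{\transp}U_1-I,\qquad U_2^{\transp}U_2-I,\qquad U_1^{\transp}U_2.
\]
For the first two, the derivative condition of that lemma follows from
symmetry. All three matrices vanish, and \(f\) is of type (B).
\end{proof}

\section{Classification, Branched Surfaces, and Examples}
\label{sec:conclusion}

\subsection{Conclusion of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Part (i) is Theorem~\ref{thm:negative}. Since \(M\) is simply connected, it
has a developing map \(\delta:M\to\mathbb M_K\).
Corollary~\ref{cor:continuation} gives a harmonic map \(\widehat f\) of
constant energy density with \(f=\widehat f\circ\delta\) on a disc. By
analyticity the equality holds on \(M\). If \(K>0\), the Hopf differential
of \(\widehat f\) vanishes, so \(\widehat f\) is homothetic and minimal. This
proves (ii). Part (iii) follows from Proposition~\ref{prop:angle}, since
the cosine of the K\"ahler angle of a conformal immersion is
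\((|\partial f|^2-|\bar\partial f|^2)/(|\partial f|^2+|\bar\partial f|^2)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadric}]
The direct assertions follow from Theorem~\ref{thm:general} and
Proposition~\ref{prop:two-families}. Conversely, a map of type (V) is
minimal in \(\mathbb{CP}^{n-1}\) and lies in the quadric, so it is minimal
there. For type (B), the unit vector
\(s=(U_1X_p+\mathrm iU_2X_q)/\sqrt2\) satisfies \(b(s,s)=0\),
\(\langle ds,s\rangle=0\), and
\(\Delta s\in\operatorname{span}(s,\overline s)\). So it defines a harmonic
map into the quadric. By \S\ref{subsec:quadric}, the induced metrics in the
two cases are
\[
 2\bigl((2\ell+1)m-2\ell^2\bigr)h^{-2}|dz|^2
 \quad\text{and}\quad
 2\bigl(p(p+1)+q(q+1)\bigr)h^{-2}|dz|^2,
\]
which have the stated curvatures.
\end{proof}

\begin{corollary}[Ohnita's conjecture]\label{cor:ohnita}
A connected oriented minimal surface of constant Gaussian curvature in
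\(\mathbb{CP}^n\) has constant K\"ahler angle. It is either locally
congruent to a Veronese sphere \([V_\ell^{(m)}]\), or flat and totally real.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:general}, \(K\geq0\) and the angle is constant. For
\(K>0\), combine Theorem~\ref{thm:general}(ii) with Theorem~\ref{thm:bjrw}.
For \(K=0\), use Ohnita's result \cite{Oh} that a flat minimal surface of
constant K\"ahler angle in \(\mathbb{CP}^n\) is totally real.
\end{proof}

The flat totally real minimal surfaces in \(\mathbb{CP}^n\) were determined
by Kenmotsu \cite{Ke}, so the local classification in that target is now
complete. In \(\mathbb{HP}^n\), Theorem~\ref{thm:general} reduces the local
problem for \(K\neq0\) to the two-spheres studied in \cite{JJ2,JJ3}.

\subsection{Branched surfaces}

\begin{corollary}[Branch points come from coverings]\label{cor:branched}
Let \(\Sigma\) be a simply connected Riemann surface and \(f\) a nonconstant,
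weakly conformal harmonic map from \(\Sigma\) to a standard target. Suppose
that the induced metric has constant curvature \(K\neq0\) away from the
branch points. Then \(K>0\) and \(f=\widehat f\circ\delta\), where
\(\delta:\Sigma\to\mathbb M_K\) is holomorphic and \(\widehat f\) is an
isometric minimal immersion of \(\mathbb M_K\). In particular, the branched
minimal two-spheres of constant curvature in \(Q_{n-2}\) are exactly the
maps of type \textup{(V)} or \textup{(B)} composed with nonconstant rational
functions.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:negative} gives \(K>0\). Identify \(\mathbb M_K\) with the
Riemann sphere. Around an arbitrary point of \(\Sigma\), take a disc on
which the vector \(\psi\) of Lemma~\ref{lem:determinant} is defined for
\(\iota\circ f\). Near an unbranched point of this disc, let \(\delta\) be a
centred coordinate for the induced metric. By \eqref{eq:determinant} and
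\eqref{eq:model-energy},
\[
 \norm\psi^2=|\chi|^2(1+|\delta|^2)^\nu
\]
for a local holomorphic function \(\chi\) without zeros.
Lemma~\ref{lem:calabi} gives \(\psi=\chi\sum_j\psi_j\delta^j\) with
orthogonal coefficients, \(\norm{\psi_0}^2=1\), and \(\norm{\psi_1}^2=\nu\).
Hence
\[
 \delta=\frac{\langle\psi,\psi_1\rangle}{\nu\langle\psi,\psi_0\rangle}
\]
extends meromorphically to the whole disc. By analyticity it pulls the
round metric back to the induced metric there. Two such maps on a connected
open set differ by a unique rotation, so they patch to a holomorphic map on
\(\Sigma\). By Theorem~\ref{thm:general}(ii), \(f=\widehat f\circ\delta\) on
an open set, and hence everywhere. If \(\Sigma=\mathbb S^2\), the
Gauss--Bonnet formula for branched metrics rules out \(K=0\), and \(\delta\)
is rational.
\end{proof}

\subsection{Comparison with the finite-isotropy classification}

The Gauss bundles of a map of type (B) are direct sums of Gauss bundles of
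two Bor\r{u}vka spheres in orthogonal subspaces. Such a map is strongly
isotropic. A sphere of finite isotropy order is therefore of type (V). This
recovers the Veronese representation and the curvature formula of
\cite[Theorem~1.1]{JJ1}, without fullness or irreducibility. The remaining
condition in (V) is linear in the Gram matrix \(U^{\transp}U\), and its
solution space is described in \cite[\S2.3]{CXX}. The maps of type (B) with
\(p\geq1\) are of the real type of \cite{JJ3}. The cases \((p,q)=(0,1)\)
and \((0,2)\) give the reducible spheres of curvature \(1\) in \(Q_2\) and
\(1/3\) in \(Q_4\) that are tabulated in \cite{JJ1}.

\subsection{Examples}

\begin{example}[The bound \(K\geq0\) is attained]
A product of two great circles in
\(Q_2\cong\mathbb S^2\times\mathbb S^2\) is a flat, totally geodesic torus.
\end{example}

\begin{example}[Finite dimension is necessary]
Write \((1-t)^{-\nu}=\sum_j\kappa_jt^j\). Calabi's map
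\(z\mapsto[(\sqrt{\kappa_j}\,z^j)_{j\geq0}]\) embeds the unit disc
holomorphically in an infinite-dimensional projective space, with constant
curvature \(-4/\nu\) \cite{Ca53}. So Theorem~\ref{thm:negative} fails in
infinite dimensions. Our proof uses the finiteness of \(n\) in
Lemmas~\ref{lem:near-identity} and~\ref{lem:counting} and in the
compactness of \(\mathcal K\).
\end{example}

\appendix

\section{Bilinear Forms on Spherical Harmonics}\label{app:boruvka}

The symmetric case \(p=q\) of the following lemma is the rigidity of the
Bor\r{u}vka spheres \cite{Ca67}.

\begin{lemma}[Vanishing along the diagonal]\label{lem:boruvka}
Let \(p,q\geq0\), and let \(\mathcal B\) be a bilinear form on
\(\mathbb R^{2p+1}\times\mathbb R^{2q+1}\). If \(\mathcal B(X_p,X_q)=0\) and
\(\mathcal B(dX_p,X_q)=0\) on \(\mathbb S^2\), then \(\mathcal B=0\).
\end{lemma}

\begin{proof}
Complexify the two irreducible \(SO(3)\)-modules. Choose weight bases
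\(v_j\), \(|j|\leq p\), and \(v'_j\), \(|j|\leq q\), for the stabilizer of a
point \(o\in\mathbb S^2\). Let \(\mathcal M\) be the complex span of all
values of \(X_p\otimes X_q\) and \(dX_p\otimes X_q\). By equivariance,
\(\mathcal M\) is a submodule of the tensor product, and \(\mathcal B\)
annihilates it. Every irreducible \(SO(3)\)-module has a nonzero vector of
weight zero. It therefore suffices to show that \(\mathcal M\) contains the
whole zero weight space, which has the basis
\[
 u_j=v_j\otimes v'_{-j},\qquad|j|\leq\min(p,q).
\]

Evaluation at \(o\) gives \(u_0\in\mathcal M\), which settles the case
\(\min(p,q)=0\). Otherwise, the complexified image of \(dX_p\) at \(o\) is
spanned by \(v_{\pm1}\), so \(v_{\pm1}\otimes v'_0\in\mathcal M\). Let
\(E_\pm\) be the raising and lowering operators. The vector
\(E_\mp(v_{\pm1}\otimes v'_0)\) is a combination of \(u_0\) and \(u_{\pm1}\)
with nonzero coefficients. Hence \(u_{\pm1}\in\mathcal M\). Finally,
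\(E_-E_+u_j\) is a combination of \(u_{j-1},u_j,u_{j+1}\), and the
coefficient of \(u_{j\pm1}\) is nonzero whenever
\(|j\pm1|\leq\min(p,q)\). Induction on \(|j|\) gives \(u_j\in\mathcal M\)
for all \(j\).
\end{proof}

\end{document}
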